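\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Vol}{Vol}
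\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Hybrid subconvexity for $\GL(n)\times\GL(2)$]
{Hybrid Subconvexity of Rankin--Selberg $L$-functions for
$\GL(n)\times\GL(2)$ and $\GL(n)\times\GL(2n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a fixed unitary cuspidal representation of $\GL(n)$ over $\Q$,
with $n$ arbitrary. For a newform $f$ of weight $k$, squarefree level $M$ and
any nebentypus, we prove
\[
L(1/2+it,\pi\times f)\ll_{\pi,\varepsilon}
M^{\frac n4+\varepsilon}(k+|t|)^{\frac n2-\delta},\qquad \delta=\delta(n)>0.
\]
The exponent of $M$ is the convexity exponent. The bound is therefore subconvex
in the full analytic conductor once $k+|t|$ exceeds an arbitrarily small power
of the level. We deduce it from a bound for $\GL(n)\times\GL(2n)$ in which half
of the local parameters are unramified at each prime of the level. The proof
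pairs the varying form with an Eisenstein series that shares a $K$-type with it
at these primes, and estimates the resulting period by van der Corput's method
in the space of lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subconvex bounds known in general rank save a power of the conductor at
places where all local parameters are large, and lose a power at the other
ramified places. In this paper we remove that loss for $\GL(n)\times\GL(2)$ at
squarefree level. All $L$-functions are written without their archimedean
factors.

\subsection{Hybrid Subconvexity for $\GL(n)\times\GL(2)$}

Fix a unitary cuspidal representation $\pi$ of $\GL(n)/\Q$. For a newform $f$
of weight $k$ and level $M$, the analytic conductor of $L(1/2+it,\pi\times f)$
is $C\asymp M^n(k+|t|)^{2n}$, and the convexity bound is $C^{1/4+\varepsilon}$.

For $n\leq2$, the subconvexity problem is solved in \cite{MV10}. For $n=3$, the
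$t$-aspect and the spectral aspect are treated in \cite{Mun18,Hua21,Han26}, and
certain hybrid ranges involving the level in \cite{KMS21,HKS23}. For standard
$L$-functions of any degree, the bounds of Nelson \cite{Nel21} and Hu--Nelson
\cite{HN25} contain the square root of the conductor at the places without
uniform growth. This is twice the convexity exponent. For odd $n$, Yang's theorem
on $\GL(n+1)\times\GL(n)$ \cite[Theorem B]{Yan23} applies to the isobaric sum of
$(n+1)/2$ copies of $f$. It saves a power of $k+|t|$, but the exponent of $M$ is
close to $n/2$. Our first result has the exponent $n/4$ and holds for every $n$.

\begin{thmx}\label{A}
For each $n\geq1$ there is $\delta>0$ with the following property. Let $\pi$ be
a unitary cuspidal representation of $\GL(n)/\Q$. Let $f$ be a holomorphic
newform of weight $k$, squarefree level $M$ and arbitrary nebentypus. Then
\begin{equation}\label{1.1}
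L(1/2+it,\pi\times f)\ll_{\pi,\varepsilon}
M^{\frac n4+\varepsilon}(k+|t|)^{\frac n2-\delta}.
\end{equation}
For a Maass newform of spectral parameter $t_f$, the same bound holds with
$k=1+|t_f|$ in any range $\min_\pm|t\pm t_f|\gg|t_f|$.
\end{thmx}

\begin{cor}
For every $\kappa>0$ there is $\delta'=\delta'(n,\kappa)>0$ such that, with
$\pi$, $f$ and $t$ as in Theorem \ref{A},
\[
L(1/2+it,\pi\times f)\ll_{\pi,\kappa}C^{\frac14-\delta'}
\qquad\text{whenever }k+|t|\geq M^\kappa.
\]
\end{cor}

\begin{remark}
When $k$ and $t$ stay bounded, \eqref{1.1} is only the convexity bound. We do
not solve the pure level-aspect problem. We have also made no attempt to
optimize $\delta$.
\end{remark}

\subsection{Uniform Parameter Growth and Siegel Level}

Let $\sigma=\sigma_1\boxplus\cdots\boxplus\sigma_r$ be an isobaric sum of
unitary cuspidal representations, of total degree $2n$. Suppose that
\begin{equation}\label{sd}
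\widetilde\sigma\otimes\omega\simeq\sigma
\end{equation}
for a unitary Hecke character $\omega$. As in \cite{Nel21,Yan23}, we say that
$\sigma$ has \emph{uniform parameter growth of size $T$} if its archimedean
factor $\prod_j\Gamma_\R(s+\lambda_j)$ satisfies
$c_\infty T\leq1+|\lambda_j|\leq C_\infty T$ for all $j$.

Let $M$ be squarefree. We say that $(\sigma,\omega)$ has \emph{Siegel level $M$}
if both are unramified at all $p\nmid M$, and one of the following holds at each
$p\mid M$.
\begin{enumerate}
\item[(a)] $\omega_p$ is unramified, and $\sigma_p$ is induced from $n$
unramified twists of the Steinberg representation of $\GL(2)$.
\item[(b)] $\omega_p$ has conductor $p$, and $\sigma_p$ is induced from $n$
unramified characters and $n$ unramified twists of $\omega_p$.
\end{enumerate}
The conductor of $\pi\times\sigma$ is then $\asymp M^{n^2}T^{2n^2}$.

\begin{thmx}\label{B}
For each $n\geq1$ there is $\delta>0$ with the following property. Let $\pi$ be
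a unitary cuspidal representation of $\GL(n)/\Q$. Let $\sigma$ satisfy
\eqref{sd}, with Siegel level $M$ and uniform parameter growth of size $T$. Then
\[
L(1/2,\pi\times\sigma)\ll M^{\frac{n^2}4+\varepsilon}\,T^{\frac{n^2}2-\delta},
\]
with a constant depending only on $\pi$, $\varepsilon$, $c_\infty$ and $C_\infty$.
\end{thmx}

\subsection{Discussion of the Proofs}

\subsubsection{The choice of period}
We pair $\sigma$ with $\Pi=\widetilde\pi\boxplus(\pi\otimes\omega)$ in the
Rankin--Selberg period for $\GL(2n)\times\GL(2n)$. By \eqref{sd},
\[
L(1/2,\Pi\times\widetilde\sigma)=|L(1/2,\pi\times\sigma)|^2.
\]
At $p\mid M$, the representations $\Pi_p$ and $\sigma_p$ contain a common
$K$-type of dimension about $p^{n^2}$. This is the square root of the conductor
of $\Pi_p\times\widetilde\sigma_p$. The $K$-type gives test vectors for the
\emph{unramified} Schwartz function, and with them Cauchy--Schwarz yields exactly
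the convexity bound in $M$. The theta series in the period has bounded level, so
any cancellation in it is a net gain.

For $n=1$, a form is paired with an Eisenstein series of the same nebentypus in
\cite{DFI02}. Isobaric powers are used in \cite{Nel21,Yan23}. For the period
method see \cite{BR10,MV10}, and for $\GL(n)\times\GL(n)$ see \cite{Blo12}.

\subsubsection{The saving}
At infinity we use a vector that is microlocalized for both representations, at
two different parameters $\tau_1$ and $\tau_2$. It is nearly an eigenvector for
each of the two centralizers, as in Nelson--Venkatesh \cite{NV21}. The first
centralizer turns the period into a sum over lattice points, which we difference.
The second turns each off-diagonal term into a classical exponential sum. Blomer
\cite{Blo20} uses exponential sums in a related way for Epstein zeta functions.

\subsubsection{The cusp}
Neither form need be cuspidal, so degenerate lattices require a separate
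argument. We prove a growth bound for a wave packet of Eisenstein series, in the
spirit of \cite[Theorem 4.1]{Nel21}, which loses no power of $M$.

\subsection{Outline of the Paper}
The test vectors are constructed in \S\ref{sec2} and \S\ref{sec3}. In
\S\ref{sec4} we define the period and express it through $L$-functions. It is
estimated in \S\ref{sec5} and \S\ref{sec6}. Theorems \ref{A} and \ref{B} are
deduced in \S\ref{sec7}.

\subsection{Further Directions}
The pure level aspect would require a saving from the primes dividing $M$
themselves. Case (b) has an archimedean analogue, namely the range where $|t|$ is
close to $|t_f|$. The same choice of $\Pi$ seems suited to that range, but we have
not treated it.

\subsection{Notation}\label{notation}
Put $d=2n$ and $G=\GL(d)$, acting on row vectors, and
$[G]=G(\Q)\backslash G(\A)$. Let $N\subset B$ be the upper unipotent and Borel
subgroups, and $K_v$ the standard maximal compact subgroups. Let $P$ be the
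stabilizer of $e=(0,\dots,0,1)$. Let $U$ be the unipotent radical of the
parabolic of type $(n,n)$, and put
\[
H\big(u\diag(m_1,m_2)k\big)=|\det m_1/\det m_2|^{1/2}.
\]
Whittaker models are taken with respect to the standard character $\psi$. They
carry the Kirillov inner product $\int_{N\backslash P}W\overline{W'}$, which is
$G$-invariant for unitary generic representations \cite{Ber84,Bar03}. At finite
places, groups of integral points have volume one.

We use freely the bounds towards Ramanujan at all places \cite{MS04}, the bound
$L(1+\varepsilon,\sigma\times\widetilde\sigma)\ll(MT)^\varepsilon$ \cite{Li10},
and the resulting convexity bounds. Convexity gives Theorem \ref{B} if
$T\ll M^\varepsilon$. We therefore assume that $T$ is large and $\log M\ll\log T$,
so that factors $M^\varepsilon$ are absorbed into $T^\varepsilon$.

Fix a finite set $S$ of primes. It contains the primes where $\pi$ ramifies, and
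all primes below a large constant depending on $n$. From now on $M$ denotes the
part of the level prime to $S$. Write $M=M_aM_b$ according to cases (a) and (b),
and put $\Sigma=\{\infty\}\cup S\cup\{p\mid M\}$. For $z\in\R$, set
\[
\alpha=\widetilde\pi,\qquad\beta=\pi\otimes\omega,\qquad
\Pi_z=\alpha|\cdot|^{iz}\boxplus\beta|\cdot|^{-iz}.
\]
In \S\S\ref{sec2}--\ref{sec6} we replace each $\sigma_j$ by
$\sigma_j|\cdot|^{iw_j}$, with generic $w_j\in[-1,1]$. The Eisenstein series
realizing $\sigma$ then has nonzero Whittaker coefficients. Our estimates are
uniform in $w$.

Finally, $\eta>0$ is a small constant, to be chosen in terms of $n$. We write
$A\lle A'$ for $A\ll T^{O(\eta)}A'$. All $O$-constants in exponents depend only
on $n$, as do the positive constants denoted by $c$.

\section{Construction of Test Vectors: The Archimedean Place}\label{sec2}

Put $\varpi_1=\Pi_{z,\infty}$ and $\varpi_2=\sigma_\infty$. Let
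$(iT\mu_1,\dots,iT\mu_d)$ be the infinitesimal character of $\varpi_2$, so that
$|\mu_j|\asymp1$. Write $\omega_\infty(x)=x^{iT\theta}$ for $x>0$. By \eqref{sd},
$\theta\ll1$.

Let $\tau_1$ and $\tau_2$ be the companion matrices of the real polynomials
$x^n(x-\theta)^n$ and $\prod_j(x-\mu_j)$. They have ones on the subdiagonal, and
their other nonzero entries lie in the last column. Since $\det\tau_1=0$ and
$|\det\tau_2|\asymp1$, we have
\begin{equation}\label{lambda}
\tau_1-\tau_2=\lambda e
\quad\text{for a column vector $\lambda$ with $|\lambda|\asymp1$.}
\end{equation}
For $X\in\mathfrak g$, put $D_j(X)=\varpi_j(X)-iT\tr(\tau_jX)$.

Let $a_T=\diag((T/2\pi)^{d-1},\dots,T/2\pi,1)$. Let $B^-\subset P$ be the lower
triangular subgroup of $\GL(d-1)$. Fix a bump function $v_0$ on its Lie algebra.
Define a unit vector $v_T\in C_c^\infty(N\backslash P,\psi)$, supported in
$Na_TB^-$, by
\begin{equation}\label{vT}
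v_T(ua_Tq)=c_T\,\psi(u)\,v_0\big(T^{1/2}(q-1)\big),\qquad u\in N(\R),\ q\in B^-(\R).
\end{equation}
Compactly supported smooth functions belong to every Kirillov model
\cite[Proposition 5]{Jac10}. Thus $v_T$ is a smooth vector of both $\varpi_1$ and
$\varpi_2$. The next lemma is a version of results in \cite[Part 3]{Nel21} and
\cite{NV21}. Its algebraic step goes back to Kostant \cite{Kos78}.

\begin{lemma}\label{lem2.1}
Let $j\in\{1,2\}$. For bounded $X_1,\dots,X_k\in\mathfrak g$ and for
$Y\in\R[\tau_j]$,
\begin{align}
\|D_j(X_1)\cdots D_j(X_k)v_T\|&\ll_kT^{k/2},\label{loc}\\
\|D_j(Y)v_T\|&\ll|Y|.\label{cent}
\end{align}
For $j=1$, the constants grow polynomially in $z$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the $\mathbb C[\hbar]$-algebra generated by $\mathfrak g$,
with relations $XY-YX=\hbar[X,Y]$. It acts by $X\mapsto\varpi_j(X)/(iT)$ and
$\hbar\mapsto1/(iT)$. Let $\mathsf E$ be the matrix over $\mathcal U$ with $(k,l)$
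entry $E_{lk}$. The elements $\tr\mathsf E^k$ are central, and they act by
$\tr\tau_j^k+O(1/T)$.

Let $\mathcal I$ be the right ideal generated by the elements $X-\tr(\tau_jX)$
with $X\in\mathfrak n$. Evaluation at $a_T$ annihilates $\mathcal IW$ for every
Whittaker function $W$. Give $E_{kl}$ degree $1+k-l$ and $\hbar$ degree $1$. Then
$\mathcal U/\mathcal I$ is graded in nonnegative degrees. Modulo $\hbar$, it is the
coordinate ring of the upper Hessenberg matrices with ones on the subdiagonal.
Such a matrix is a polynomial function of its first $d-1$ columns and its
characteristic polynomial. By the graded Nakayama lemma, every $X\in\mathfrak g$ is
therefore congruent modulo $\mathcal I$ to a fixed polynomial in $\hbar$, the
$\tr\mathsf E^k$, and elements of $\mathfrak b^-$.

Insert this into the identity
$(\varpi_j(X)W)(a_Tq)=(\varpi_j(qXq^{-1})\varpi_j(q)W)(a_T)$. We find that
$\varpi_j(X)/(iT)$ acts on $q\mapsto W(a_Tq)$ as a polynomial in the operators
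$T^{-1}\partial_q$, with coefficients that are uniformly smooth near $q=1$. On
functions of the shape \eqref{vT}, this is a scalar $c(X)$ plus $T^{-1/2}$ times an
operator preserving that shape. For $X$ in the Lie algebra of $P$, one may take
$c(X)=\tr(\tau_jX)$. Applying the central elements shows that the matrix
representing $c$ has the characteristic polynomial of $\tau_j$, up to $O(T^{-1/2})$.
Hence $c(X)=\tr(\tau_jX)+O(T^{-1/2})$ for all bounded $X$. This proves \eqref{loc}.

Now expand $(\tr\mathsf E^k)v_T$ in the operators $D_j$. The constant term is
$\tr(\tau_j^k)v_T$, and the linear term is $k(iT)^{-1}D_j(\tau_j^{k-1})v_T$. The
other terms are $O(1/T)$ by \eqref{loc}. This proves \eqref{cent}.
\end{proof}

The vector $e$ is cyclic for $\tau_j$. Hence there is a unique linear map
$a_j:\R^d\to\R[\tau_j]$ with $e\,a_j(x)=x$. For $x$ near $e$, put
\[
\chi_j(x)=\exp\big(iT\tr(\tau_j\log a_j(x))\big).
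\]
Integrating \eqref{cent} gives
\begin{equation}\label{equiv}
\|\varpi_j(a_j(x))v_T-\chi_j(x)v_T\|\ll|x-e|.
\end{equation}
Since $a_j(x)$ commutes with $\tau_j$, the vector $\varpi_j(a_j(x))v_T$ again
satisfies \eqref{loc}. Finally, for small $u\in\R^d$ we have
\begin{equation}\label{cocycle}
a_j(x+ua_j(x))=a_j(e+u)a_j(x),\qquad\chi_j(x+ua_j(x))=\chi_j(e+u)\chi_j(x).
\end{equation}

\section{Construction of Test Vectors: Ramified Places}\label{sec3}

\subsection{Jacquet Integrals}
Consider a standard parabolic with equal blocks and unipotent radical $U'$. Let
$w$ be the permutation matrix that reverses the blocks. For a section $F$ induced
from a unitary generic representation in its Whittaker model, put
\[
J(F)(g)=\int_{U'}F(wug)(1)\,\overline{\psi(u)}\,du.
\]
We use the following facts.
\begin{enumerate}
\item[(J1)] $J$ is a multiple of a unitary map, and the multiple does not depend
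on the inducing representation \cite[Appendix A]{FLO12}. At a prime $p$ the multiple
is $1+O(1/p)$, as one sees from spherical vectors.
\item[(J2)] For a smooth flat section, $J(F)(g)$ is entire in the unramified
twisting parameters. It converges absolutely far enough in the positive chamber.
It is polynomially bounded in vertical strips, locally uniformly in $g$
\cite{Jac09}. At a finite place it is a Laurent polynomial \cite{CS80}.
\item[(J3)] Let $F$ be a flat section of an unramified principal series, fixed by
the principal congruence subgroup of level $p$. Let $a$ be diagonal with bounded
valuations. Then the degree of $J(F)(a)$ is bounded independently of $p$. Indeed,
$F$ is a combination of $K_p$-translates of the standard Iwahori-fixed vectors.
Their Whittaker values are given by polynomials in $p^{-1}$ and the Satake
parameters that do not depend on $p$ \cite{BBBG}.
\end{enumerate}

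\subsection{The Primes in $S$}
For $p\in S$, the representations $\Pi_{z,p}$ and $\sigma_p$ have bounded conductor.
In both we take the Howe vector of one fixed large level; see \cite[\S5]{CST17} and
\cite[\S3]{HN25}. These vectors are fixed by the principal congruence subgroup of a
fixed level $p^{k_0}$. They all restrict to the same nonzero function in
$C_c^\infty(N\backslash P,\psi)$, which is supported on $|\det|=1$.

\subsection{The Primes Dividing $M$}
Let $p\mid M$, and let $\chi$ be the character of $\F_p^\times$ defined by $\omega_p$.
Let $\cV$ be the representation of $G(\F_p)$ induced from the character
$\chi(\det m_2)$ of the parabolic of type $(n,n)$. It has a basis $\delta_Y$ indexed
by the $n$-dimensional subspaces $Y\subset\F_p^d$.

In case (b), $\cV$ is irreducible, and we put $\rho=\cV$. It occurs exactly once in
each of $\Pi_{z,p}$ and $\sigma_p$. In case (a), we have $\cV=\cV'\oplus\rho$, where
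$\cV'$ is the permutation representation on $(n-1)$-dimensional subspaces and $\rho$
is irreducible. In both cases $\dim\rho=(1+O(1/p))p^{n^2}$.

Put
\[
a_p=\diag(p^{-n},p^{1-n},p^{1-n},\dots,p^{-1},p^{-1},1),\qquad|\det a_p|=p^{n^2}.
\]
Let $\vartheta(u)=\psi(a_pua_p^{-1})$. This character of $N(\F_p)$ is nontrivial
exactly on the simple roots of odd index.

\begin{lemma}\label{lem3.1}
A character of $N(\F_p)$ occurring in $\cV$ or its dual is not nontrivial on two
consecutive simple roots. The character $\vartheta$ occurs exactly once.
\end{lemma}

\begin{proof}
Every orbit of $N(\F_p)$ contains a coordinate subspace $Y$. The orbit supports an
eigenvector if and only if the character is trivial on the stabilizer of $Y$. The
$i$-th simple root group stabilizes $Y$ unless $e_i\in Y$ and $e_{i+1}\notin Y$.
This gives the first claim. For $\vartheta$, the only possibility is
$Y_0=\langle e_1,e_3,\dots,e_{d-1}\rangle$, and it does occur.
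\end{proof}

Let $Q$ be the parabolic of type $(2,\dots,2)$. Let $\St$ be the space of functions
of mean zero on $\mathbb P^1(\F_p)$, with the counting norm. Let $\xi\in\St$ be a unit
eigenvector of the upper unipotent subgroup, with character $x\mapsto\psi(x/p)$.
Induced representations are normed by the probability measure on flags.

\begin{lemma}\label{lem3.2}
In case (a), $\Ind_{Q(\F_p)}^{G(\F_p)}\St^{\otimes n}$ contains a copy of $\rho$. A
unit $\vartheta$-eigenvector $F$ in this copy satisfies
$|\langle F(w),\xi^{\otimes n}\rangle|\geq1-O(1/p)$.
\end{lemma}

\begin{proof}
View sections as functions of flags $\mathcal F=(\mathcal F_i)$ with
$\dim\mathcal F_i=2i$. Define an equivariant map $\iota$ on $\cV$ as follows. If $Y$
induces a line in each $\mathcal F_i/\mathcal F_{i-1}$, let $\iota\delta_Y(\mathcal F)$
be the tensor product of the projections to $\St$ of the corresponding delta
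functions. Otherwise let it be zero.

For a fixed flag, $(p+1)^np^{n(n-1)/2}$ subspaces are in this position. Hence
\[
\|\iota\delta_Y\|^2=(1+O(1/p))\,p^{-n(n-1)/2}.
\]
A subspace of dimension $n-1$ induces zero in some graded piece, and $\St$ has no
invariant vectors. By Mackey theory, $\iota$ vanishes on $\cV'$. So $\iota$ is a
multiple of an isometry on $\rho$. Taking the trace of $\iota^*\iota$ gives
$\|\iota\|^2=(1+O(1/p))p^{-n(n-1)/2}$.

The orbit of $Y_0$ consists of the $p^{n(n+1)/2}$ subspaces $Y(t)$ spanned by the
vectors $e_{2i-1}+\sum_{j\geq i}t_{ij}e_{2j}$. The $\vartheta$-eigenvector is
$\xi_0=\sum_t\psi(\pm\sum_it_{ii}/p)\,\delta_{Y(t)}$, with the appropriate sign.
Therefore $\|\iota\xi_0\|^2\leq(1+O(1/p))p^n$.

The point $w$ corresponds to the flag $\mathcal F_i=\langle e_1,\dots,e_{2i}\rangle$.
The subspace $Y(t)$ contributes there exactly when $t$ is diagonal. So
$\iota\xi_0(w)$ equals $p^{n/2}\xi^{\otimes n}$, up to a scalar of modulus one.
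\end{proof}

Let $\varrho$ be $\Pi_{z,p}$ or $\sigma_p$. We regard a $K_p$-map $\bW$ from $\rho$ to
the Whittaker model of $\varrho$ as a Whittaker function with values in $\rho^*$. For
two such maps, put
\begin{align*}
\Psi(s;\bW,\bW')&=\int_{N\backslash G}\langle\bW(g),\bW'(g)\rangle
\mathbf 1_{\Z_p^d}(eg)|\det g|^s\,dg\\
&=\sum_{|a_d|\leq1}\langle\bW(a),\bW'(a)\rangle\,\delta_B(a)^{-1}|\det a|^s.
\end{align*}
The sum is over diagonal matrices modulo units. For $\bW=\bW'$, the value at $s=1$ is
$(1+O(1/p))$ times the square of the Hilbert--Schmidt norm, with a factor depending
only on $p$.

The functional $\bW(a)$ transforms under $N(\Z_p)$ by $\psi(a\cdot a^{-1})$. Suppose
it is nonzero. By Lemma \ref{lem3.1}, we have $|a_i/a_{i+1}|\leq p$ for all $i$, and
equality never holds for two consecutive $i$. Since
$|\det a|=|a_d|^d\prod_i|a_i/a_{i+1}|^i$, all terms of the sum satisfy
\begin{equation}\label{supp}
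|\det a|\leq p^{n^2},\qquad\text{with equality only for }a=a_p.
\end{equation}
Moreover, $\bW(a_p)$ lies on a fixed line in $\rho^*$. Choose a unit vector $\ell$ on
this line, and define $\tp(\bW)$ by
\[
p^{n^2/2}\delta_B(a_p)^{-1/2}\bW(a_p)=\tp(\bW)\,\ell.
\]
Our test vector $\bW_\varrho$ is the one representing the functional $\tp$ with respect
to the inner product $\Psi(1;\cdot,\cdot)$. Put
\[
m(\varrho)=\tp(\bW_\varrho)=\Psi(1;\bW_\varrho,\bW_\varrho)
=\max_{\bW}\frac{|\tp(\bW)|^2}{\Psi(1;\bW,\bW)}\leq1.
\]

\begin{prop}\label{prop3.3}
We have
\begin{equation}\label{localzeta}
\Psi(s;\bW_{\Pi_{z,p}},\bW_{\sigma_p})
=m(\Pi_{z,p})\,m(\sigma_p)\,p^{n^2(s-1)}L(s,\Pi_{z,p}\times\widetilde\sigma_p),
\end{equation}
and $m(\sigma_p)\gg_n1$. In case (b), $m(\Pi_{z,p})$ is independent of $z$ and is
$\gg_n1$. In case (a), it is a Laurent polynomial in $p^{2iz}$ of degree $O_n(1)$, and
$m(\Pi_{z,p})=1+O_n(p^{-1/2})$.
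\end{prop}

\begin{proof}
Let $\varrho\times\widetilde\varrho'$ have conductor exponent $2n^2$. The quotient
$\Psi(s;\bW,\bW')/L(s,\varrho\times\widetilde\varrho')$ is a Laurent polynomial in $p^s$
\cite{JPSS83}. By \eqref{supp}, its exponents are at most $n^2$. The same holds for the
dual zeta integral, since $\mathbf 1_{\Z_p^d}$ is self-dual. The $\epsilon$-factor is a
constant times $p^{-2n^2s}$. So the local functional equation shows that the exponents
are also at least $n^2$. Comparing leading coefficients, we obtain
\begin{equation}\label{monomial}
\Psi(s;\bW,\bW')=\tp(\bW)\overline{\tp(\bW')}\,p^{n^2(s-1)}
L(s,\varrho\times\widetilde\varrho').
\end{equation}

The conductor exponent is $2n^2$ for $\Pi_{z,p}\times\widetilde\sigma_p$, which gives
\eqref{localzeta}. It is also $2n^2$ for $\sigma_p\times\widetilde\sigma_p$, and in case
(b) for $\Pi_{z,p}\times\widetilde\Pi_{z,p}$. For these two pairs, \eqref{monomial} gives
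$m(\varrho)=L(1,\varrho\times\widetilde\varrho)^{-1}\gg_n1$. In case (b) this value does
not depend on $z$, because $L(s,\alpha_p\times\widetilde\beta_p)=1$.

It remains to treat $\Pi_{z,p}$ in case (a). The assertion on the degree follows from
(J1) and (J3). By the classification of the unitary dual \cite{Tad86}, $\Pi_{z,p}$ is
induced from $Q$ by a product of $n$ \emph{unitary} generic unramified representations
of $\GL(2)$. Each of them contains $\St$. The Kirillov function of $\xi$ is constant on
its support $p^{-1}+\Z_p$, so it has modulus $(p-1)^{1/2}$ there.

Twist the $n$ factors by $|\det|^{s_i}$, with $s_i\in i\R$. For $F$ as in Lemma
\ref{lem3.2}, a change of variables in the Jacquet integral gives
\[
|J(F)(a_p)|=\delta_Q(a_p)^{1/2}(p-1)^{n/2}\,|\mathcal P(\zeta)|.
\]
Here $\mathcal P$ is a polynomial in the variables $\zeta_i=p^{s_{i+1}-s_i}$, of bounded
degree by (J3). Its constant term comes from the integral points of the unipotent radical,
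and equals $\langle F(w),\xi^{\otimes n}\rangle$.

Let $\bW$ be the restriction of $J$ to this copy of $\rho$. Since
$\delta_B(a_p)=p^n\delta_Q(a_p)$, fact (J1) gives
\[
|\tp(\bW)|^2/\Psi(1;\bW,\bW)=(1+O(1/p))\,|\mathcal P(\zeta)|^2.
\]
The left side is at most $1$ for every unitary $\zeta$. By Lemma \ref{lem3.2},
$|\mathcal P(0)|\geq1-O(1/p)$. By Parseval, all other coefficients of $\mathcal P$ are
$O(p^{-1/2})$. Taking $\zeta=(1,\dots,1)$ completes the proof.
\end{proof}

\subsection{Dependence on the Spectral Parameter}
For $v\in\Sigma$, let $F_{v,z}$ be the section of
$\Ind(\alpha_v|\cdot|^{iz}\otimes\beta_v|\cdot|^{-iz})$ whose Jacquet integral is our
test vector in $\Pi_{z,v}$. Restriction to $K_v$ places these sections in a fixed Hilbert
space.

\begin{lemma}\label{lem3.4}
The map $z\mapsto F_{v,z}$ extends holomorphically to $\im z>0$, with
$\|F_{v,z}\|\ll r_v^{-2\im z}$. Here $r_\infty\gg T^{n^2/2}$, and
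\[
r_p\gg1\ \ (p\in S),\qquad r_p=p^{n^2/4}\ \ (p\mid M_a),\qquad
r_p=p^{n^2/2}\ \ (p\mid M_b).
\]
The same holds with $(\alpha,\beta,z)$ replaced by $(\beta,\alpha,-z)$.
\end{lemma}

\begin{proof}
Write $J_z$ for the Jacquet integral with parameter $z$. Suppose first that
$v\nmid M_b$. The test vector represents a functional $\ell_v$ of norm $O(1)$. This
functional involves only the values $W(g)$ on a compact set, independent of $z$, on
which $H(g)\geq r_v$.

Let $F$ be a smooth flat section. We have $H(wug)\leq H(g)^{-1}$ for $u\in U$. So absolute
convergence gives $\ell_v(J_zF)\ll_Fr_v^{2\im z}$ when $-\im z$ is large. On the real line,
$\ell_v(J_zF)\ll\|F\|$ by (J1). By (J2) and Phragm\'en--Lindel\"of,
\[
\ell_v(J_zF)\ll r_v^{2\im z}\|F\|\qquad(\im z\leq0).
\]
Up to the constant in (J1), the required extension is defined by
$\langle F,F_{v,z}\rangle=\ell_v(J_{\bar z}F)$.

Now let $p\mid M_b$, and let $F$ be the inclusion of $\rho$. Then $c(z)=\tp(J_zF)$ is a
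Laurent polynomial in $p^{iz}$. By Proposition \ref{prop3.3}, it has constant modulus on
$\R$. Hence $c(z)=c(0)p^{-i\kappa z}$ for some $\kappa$. Complex conjugation followed by
a twist by $\omega_p$ exchanges $\alpha_p$ and $\beta_p$. So the integral $J'$ for the
opposite order has the same exponent $\kappa$.

We have $J_z=C(z)J'_{-z}\circ\mathsf M(z)$, where $\mathsf M(z)$ is the intertwining
operator and $C(z)$ is the local coefficient \cite{Sha10}. Here $C(z)$ is a constant times
$\gamma(2iz,\alpha_p\times\widetilde\beta_p,\psi)$, and hence a constant times $p^{-2in^2z}$.
It follows that $\mathsf M(z)$ acts on $\rho$ by a monomial. On the other hand,
$\mathsf M(z)$ is a power series in $p^{-2iz}$. Its constant term is the intertwining
operator for $G(\F_p)$, which is nonzero. Thus $\mathsf M(z)$ is constant on $\rho$, and
$2\kappa=2n^2$. Finally, $F_{p,z}$ is a bounded constant times $p^{in^2z}F$.
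\end{proof}

\section{The Spectral Side}\label{sec4}

\subsection{The Automorphic Forms}
Let $E_z\in\Pi_z$ and $\phi_2\in\sigma$ be the automorphic forms with the following
Whittaker functions: our test vectors at $v\in\Sigma$, and the normalized spherical
functions elsewhere. Both take values in $\bigotimes_{p\mid M}\rho_p^*$. For a smooth vector
$v\in\varpi_2$, let $\phi_2[v]$ be the form obtained by replacing $v_T$ with $v$.

Call $h(s,z)$ \emph{admissible} if it satisfies two conditions.
\begin{itemize}
\item It is the Fourier transform of a smooth function supported in
$[-10\eta\log T,10\eta\log T]^2$, each derivative of which has $L^1$-norm $O(T^\eta)$.
\item If $L(1+2iz,\alpha\times\widetilde\beta)$ has a pole at $z_0\in\R$, then $h(s,z_0)=0$
for all $s$.
\end{itemize}
For such $h$, define the wave packet
\[
\phi_1(g)=\iint_{\R^2}h(s,z)\,(T^n|\det g|)^{is}E_z(g)\,ds\,dz.
\]
By the Plancherel formula for Eisenstein series, $\phi_1$ and its derivatives lie in
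$L^2([G])$. In particular, $\phi_1$ is smooth and of moderate growth. It is supported on
\begin{equation}\label{detrange}
T^{-n-10\eta}\leq|\det g|\leq T^{-n+10\eta}.
\end{equation}
All integrals below are restricted to this range, enlarged by a bounded factor.

\subsection{The Period}
Put $\Omega=\prod_{p\notin S}\Z_p^d\times\prod_{p\in S}(e+p^{k_0}\Z_p^d)$, and
\[
\cY=P(\Q)\backslash\{y\in P(\R)\times G(\A_{\rm fin}):ey_{\rm fin}\in\Omega\},
\qquad d\mu(y)=|\det y|\,dy,
\]
where $dy$ is left Haar measure. Our period is
\[
I(h)=\int_\cY\langle\phi_1(y),\phi_2(y)\rangle\,d\mu(y).
\]

The \emph{generic part} of a form with Whittaker function $W$ is
$\sum_{\gamma\in N(\Q)\backslash P(\Q)}W(\gamma g)$. A compactly supported Kirillov function
has zero image in every proper standard Jacquet module. By our choices at $S$, the form
$\phi_2[v]$ therefore has no constant terms on $\cY$. So it is rapidly decreasing there and
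equals its generic part. Consequently, a pairing with $\phi_2[v]$ over $\cY$ converges, and
it involves only the generic part of the other form.

\begin{lemma}\label{lem4.1}
Suppose that $\|v\|\ll1$, and that $\|\varpi_2(X)v\|\ll T$ for bounded $X$. Then
\[
\int_\cY\|\phi_2[v]\|^2\,d\mu\ll T^\varepsilon(\|v\|^2+T^{-100}).
\]
The same holds for the generic part of $E_z$, with polynomial dependence on $z$. For that
generic part, $\Omega$ may be replaced by $\widehat\Z^d$.
\end{lemma}

\begin{proof}
Insert the factor $(T^d|\det y|)^\varepsilon\geq1$ and unfold. The places outside $\Sigma$
give $L^\Sigma(1+\varepsilon,\sigma\times\widetilde\sigma)\ll T^\varepsilon$. By \eqref{supp},
a prime $p\mid M$ gives at most $p^{n^2\varepsilon}$. The primes in $S$ give $O(1)$, since the
vectors there have bounded level and bounded norm. At infinity, we have
$|a_i/a_{i+1}|\,|W(ak)|\ll\sum_X|\varpi_2(X)W(ak)|$, with $X$ running over a basis of
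$\mathfrak g$. By H\"older's inequality, the archimedean factor is
$\ll\|v\|^{2-O(\varepsilon)}T^{O(\varepsilon)}$. The proof for $E_z$ is the same.
\end{proof}

Put $X_0=(T^nM^{n^2}\det a_T)^{1/2}\asymp M^{n^2/2}T^{n^2}$, and
\[
m(z)=\prod_{p\mid M_a}m(\Pi_{z,p}),\qquad
m_\infty(s)=\int_{N\backslash P}|v_T(q)|^2\,|\det q/\det a_T|^{is}\,dq.
\]
Unfolding $I(h)$ and applying Proposition \ref{prop3.3} gives the following.

\begin{prop}\label{prop4.2}
For a constant $c_\sigma\gg T^{-\varepsilon}$, the period $I(h)$ equals
\begin{equation}\label{unfold}
c_\sigma\iint h(s,z)X_0^{2is}m_\infty(s)m(z)
L^S(1+is+iz,\alpha\times\widetilde\sigma)L^S(1+is-iz,\beta\times\widetilde\sigma)\,ds\,dz,
\end{equation}
where the integral is over $z\in\R$ and $\im s=-\varepsilon$.
\end{prop}

\section{Geometric Side: The Cuspidal Region}\label{sec5}

To $g\in[G]$ we attach the sets
\[
\Lambda_g=\{xg_\infty:x\in\Q^d,\ xg_{\rm fin}\in\widehat\Z^d\},\qquad
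\Lambda_g^\flat=\{xg_\infty:x\in\Q^d,\ xg_{\rm fin}\in\Omega\}.
\]
Then $\Lambda_g\subset\R^d$ is a lattice of covolume $|\det g|$. The set $\Lambda_g^\flat$ is
a coset of $Q_0\Lambda_g$, where $Q_0=\prod_{p\in S}p^{k_0}$. Put
\[
r_0=T^{-1/2+10\eta},\qquad\cN(g)=\#\{x\in\Lambda_g:|x|\leq r_0\},\qquad
d\nu(g)=r_0^{-d}|\det g|\,dg.
\]
In the range \eqref{detrange}, we have $d\nu=T^{O(\eta)}dg$.

\begin{prop}\label{prop5.1}
We have $\int_{[G]}\|\phi_1(g)\|^2\cN(g)\,d\nu(g)\lle1$.
\end{prop}

\begin{proof}
By Minkowski's theorem, $\cN(g)\geq2$. So it is enough to count nonzero vectors, and then the
integral unfolds to $P(\Q)\backslash G(\A)$. Apply Parseval to the columns of $N$, one at a time,
starting from the last. The trivial character at the $j$-th step gives a Whittaker coefficient of
the constant term along the parabolic of type $(d-j,j)$. This vanishes unless $j=n$. Hence only two
terms remain.

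The first is the generic term. Write $g_\infty$ as the product of an element of $P(\R)$, a scalar
of size at most $r_0$, and an element of $K_\infty$. Lemma \ref{lem4.1} then shows that this term
is $\lle1$.

The second term is
\begin{equation}\label{deg}
\lle\int_K\int_{[\GL(n)]^2}\|\phi_{1,U}(mk)\|^2\,\cN'(m_2)\,\delta(m)^{-1}\,dm\,dk.
\end{equation}
Here $m=\diag(m_1,m_2)$, the function $\phi_{1,U}$ is the constant term, and $\delta$ is the modular
character. Also, $\cN'(m_2)$ counts the nonzero vectors of length at most $r_0$ in the rank $n$
lattice attached to $m_2$.

Let $\varphi$ be a vector in a unitary twist of $\pi$ or $\widetilde\pi$, spherical outside $\Sigma$.
For every $D>0$,
\begin{equation}\label{RSn}
\int_{|\det m_2|\asymp D}|\varphi(m_2)|^2\cN'(m_2)\,dm_2\ll T^\varepsilon r_0^nD^{-1}\|\varphi\|^2.
\end{equation}
To see this, insert the factor $|\det m_2|/D$ and unfold. The places in $\Sigma$ contribute a positive
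measure in the determinant, of total mass $\ll T^\varepsilon r_0^n\|\varphi\|^2$. The other places
contribute sums $\sum_{l\asymp X}\lambda_{\pi\times\widetilde\pi}(l)/l$, which are bounded uniformly
in $X$. Note that $r_0^n/|\det m_2|\lle H(m)$ by \eqref{detrange}.

By the Casselman--Shalika formula, $E_z$ is the Eisenstein series attached to the section
\begin{equation}\label{section}
L^\Sigma(1+2iz,\alpha\times\widetilde\beta)\bigotimes_{v\in\Sigma}F_{v,z},
\end{equation}
with spherical components outside $\Sigma$. It is also attached to the analogous section for
$(\beta,\alpha,-z)$. By the functional equation, its constant term is the sum of these two sections.
We treat the first; the second is symmetric.

In the integral defining $\phi_{1,U}$, move $z$ to the line $\im z=1/4\pm\varepsilon$. Take the plus
sign where $H(m)\geq1$ and the minus sign elsewhere. This is allowed by Lemma \ref{lem3.4} and the
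admissibility of $h$. On the new line, the dependence on $m$ contributes the factor
$\delta(m)^{1/2}H(m)^{-1/2\mp2\varepsilon}$. Lemma \ref{lem3.4} gives
\[
\prod_{v\in\Sigma}\|F_{v,z}\|\ll T^{O(\varepsilon)}\,(TM_b)^{-n^2/4}M_a^{-n^2/8}.
\]

The $L$-function in \eqref{section} is now evaluated at real part $1/2\mp2\varepsilon$. By convexity,
the full $L$-function is $\ll(TM_b)^{n^2/4+O(\varepsilon)}(1+|z|)^{O(1)}$. It has trivial Euler factors
at $p\mid M_b$. Consider $p\mid M_a$. At most $n/2$ Satake parameters of $\widetilde\pi_p$ have modulus
greater than $1$, and all have modulus less than $p^{1/2}$. So the inverse Euler factor at $p$ is
$\ll p^{n^2/8+O(\varepsilon)}$.

Thus \eqref{section} has norm $\ll T^{O(\varepsilon)}(1+|z|)^{O(1)}$ on the new line. By Minkowski's
inequality and \eqref{RSn}, the range $H(m)\asymp H_0$ contributes $\lle H_0^{\mp4\varepsilon}$ to
\eqref{deg}. Summing over dyadic $H_0$ completes the proof.
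\end{proof}

\section{Geometric Side: Cancellation over Lattice Points}\label{sec6}

This section proves the following estimate.

\begin{prop}\label{prop6.1}
There is $c_1=c_1(n)>0$ such that $I(h)\lle T^{-c_1}$ for all admissible $h$.
\end{prop}

Let $Z$ be a large integer, which will be a small power of $T$. Near $P(\R)$ we may write
$g=ya_j(x)$ with $x=eg_\infty$. With a suitable normalization of Haar measure, this gives
\begin{equation}\label{fold}
\int_{[G]}\sum_{x\in\Lambda_g^\flat}\mathcal G(g,x)\,d\nu(g)
=r_0^{-d}\int_{\R^d}\int_\cY\mathcal G(ya_j(x),x)\,d\mu(y)\,dx
\end{equation}
for $j=1,2$ and any function $\mathcal G$ supported on $x$ near $e$. Write
$s_1(\Lambda)\leq\dots\leq s_d(\Lambda)$ for the successive minima of a lattice. A ball of radius $R$
contains $\ll\prod_i(1+R/s_i)$ lattice points, and this is sharp for balls centered at the origin.

\subsection{A Maximal Inequality}
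For $v\in\varpi_2$, put
\begin{gather*}
\Phi_g[v](X)=e^{-iT\tr(\tau_2X)}\phi_2[v](g\exp X),\\
\cM[v](g)=\sup_{|X|\leq Z^4r_0}\big(\|\Phi_g[v](X)\|+T^{-1/2}\|\nabla\Phi_g[v](X)\|\big).
\end{gather*}

\begin{lemma}\label{lem6.2}
If $v$ satisfies \eqref{loc} for $j=2$ and all $k\geq0$, then
\[
\int_\cY\cM[v]^2\,d\mu\lle Z^{O(1)}(\|v\|+T^{-50}).
\]
\end{lemma}

\begin{proof}
Use the variable $T^{1/2}X$. A derivative of $\Phi_y[v]$ of bounded order is a combination of the
functions $\Phi_y[v']$, where $v'=T^{-l/2}D_2(X_1)\cdots D_2(X_l)v$. The coefficients are $\lle Z^{O(1)}$.
For each $X$, apply Lemma \ref{lem4.1} to the vectors $\varpi_2(\exp X)v'$. This gives
\[
\int_\cY\|\Phi_y[v]\|_{L^2}^2d\mu\lle Z^{O(1)}(\|v\|^2+T^{-100}),\qquad
\int_\cY\|\Phi_y[v]\|_{H^k}^2d\mu\lle Z^{O(1)},
\]
where $H^k$ is the Sobolev norm with $k=d^2+3$. Now use the interpolation inequality
$\|\Phi\|_{C^1}^2\ll\|\Phi\|_{L^2}\|\Phi\|_{H^k}$ and Cauchy--Schwarz.
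\end{proof}

\subsection{The Off-Diagonal Terms}
Consider the cubic form $\mathcal C(u)=e\,a_2(u)^3\lambda$ on $\R^d$. Its differential at $e$ is
$u\mapsto3u\lambda$. By \eqref{lambda}, there is a unit vector $u_0$ with $|\mathcal C(u_0)|\gg1$.

\begin{lemma}\label{lem6.3}
Let $\Xi(\Lambda,u)$ be a bounded function of a lattice $\Lambda$ and a vector $u\in Q_0\Lambda$. Suppose
that it is supported on
\[
s_d(\Lambda)\ll Zr_0,\qquad Z^2r_0\ll|u|\ll Z^3r_0,\qquad|\mathcal C(u)|\gg|u|^3.
\]
Suppose also that $\Xi(\Lambda b,ub)=\Xi(\Lambda,u)+O(|b-1|)$ for $b\in G(\R)$ near $1$. Then
\[
\mathcal O:=\int_\cY\sum_u\Xi(\Lambda_y,u)\chi_1(e+u)
\big\langle\phi_2(ya_1(e+u)^{-1}),\phi_2(y)\big\rangle d\mu(y)\lle Z^{O(1)}T^{-1/16}.
\]
\end{lemma}

\begin{proof}
The sum over $u$ has $\lle Z^{O(1)}$ terms. Let $\mathcal B$ be the ball of radius $T^{-1/8}$ about $e$.
For $x\in\mathcal B$, put $b=a_2(x)$. In both entries of the inner product, replace $\phi_2$ by
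$\overline{\chi_2(x)}\phi_2(\cdot\,b)$. Also replace $\Xi(\Lambda_y,u)$ by $\Xi(\Lambda_yb,ub)$. By
\eqref{equiv} and Lemma \ref{lem6.2}, the error is $\lle Z^{O(1)}T^{-1/16}$.

Average over $x$ and apply \eqref{fold} with $j=2$. Up to that error, $\mathcal O$ equals
\begin{equation}\label{O2}
\frac{r_0^d}{\Vol\mathcal B}\int_{[G]}\sum_u\Xi(\Lambda_g,u)
\sum_{x\in\Lambda_g^\flat\cap\mathcal B}
e^{iT\tr((\tau_1-\tau_2)Y)}\big\langle\Phi_g[v_T](-b^{-1}Yb),\phi_2(g)\big\rangle d\nu(g),
\end{equation}
where $Y=\log a_1(e+ub^{-1})$. We have used that $b$ commutes with $\tau_2$.

As $x$ varies, $b^{-1}Yb$ changes by $O(|u|T^{-1/8})$. So the inner product changes by
$\lle Z^{O(1)}T^{-1/8}\cM[v_T](g)^2$. By \eqref{lambda}, the phase is $TeY\lambda$. The difference
$eY-ub^{-1}$ is a smooth function of $ub^{-1}$ that vanishes to second order at $0$. So the phase
equals $Tub^{-1}\lambda$, plus a term independent of $x$, plus $O(T|u|^2T^{-1/8})$. The last error is
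$\lle Z^{O(1)}T^{-1/8}$.

We claim that
\begin{equation}\label{expsum}
\sum_{x\in\Lambda_g^\flat\cap\mathcal B}\exp\big(iTua_2(x)^{-1}\lambda\big)
\lle Z^{O(1)}T^{-1/8}\,\#(\Lambda_g^\flat\cap\mathcal B).
\end{equation}
Split the sum into progressions $x+ju$. There are $\lle Z^{O(1)}T^{-3/8}\#(\Lambda_g^\flat\cap\mathcal B)$
of them, and each has length $\ll T^{3/8}$. The second derivative of the phase in $j$ is
\[
2T\,e\,a_2(u)^3a_2(x+ju)^{-3}\lambda=2T\big(\mathcal C(u)+O(|u|^3T^{-1/8})\big).
\]
It has size $T|u|^3=T^{-1/2+O(\eta)}Z^{O(1)}$. By van der Corput's second derivative test
\cite[Corollary 8.13]{IK04}, each progression contributes $\lle Z^{O(1)}T^{1/4}$. This proves
\eqref{expsum}.

It follows that \eqref{O2} is
\[
\lle Z^{O(1)}T^{-1/8}\frac{r_0^d}{\Vol\mathcal B}
\int_{[G]}\cM[v_T](g)^2\,\#(\Lambda_g^\flat\cap\mathcal B)\,d\nu(g).
\]
Unfold again by \eqref{fold}. Then apply Lemma \ref{lem6.2}, with $2Z$ in place of $Z$, to the vectors
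$\varpi_2(a_2(x))v_T$.
\end{proof}

\subsection{Proof of Proposition \ref{prop6.1}}
Put $R=Z^3r_0$. Let $\gamma(x)=\gamma_0((x-e)/R)$, where $\gamma_0\geq0$ is a fixed bump function of
integral $1$. For $x$ in the support of $\gamma$, replace $\phi_1(y)$ in $I(h)$ by
$\overline{\chi_1(x)}\phi_1(ya_1(x))$. By \eqref{equiv} and Lemma \ref{lem4.1}, the error is $\lle R$.
Average over $x$ and apply \eqref{fold} with $j=1$. Up to that error,
\begin{equation}\label{I2}
I(h)=\int_{[G]}\Big\langle\phi_1(g),\ Z^{-3d}\sum_{x\in\Lambda_g^\flat}A(g,x)\Big\rangle d\nu(g),
\end{equation}
where $A(g,x)=\gamma(x)\chi_1(x)\phi_2(ga_1(x)^{-1})$. By \eqref{fold} and Lemma \ref{lem4.1}, we also have
\begin{equation}\label{A2}
Z^{-3d}\int_{[G]}\sum_{x\in\Lambda_g^\flat}\|A(g,x)\|^2\,d\nu(g)\lle1.
\end{equation}

\subsubsection{Degenerate lattices}
Suppose that $s_d(\Lambda_g)>Zr_0$. Then the sum over $x$ has $\ll Z^{3d-1}\cN(g)$ nonzero terms. By
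Cauchy--Schwarz, \eqref{A2} and Proposition \ref{prop5.1}, these $g$ contribute $\lle Z^{-1/2}$ to
\eqref{I2}.

\subsubsection{The remaining lattices}
Let $\Upsilon(\Lambda)\geq0$ be a bounded Lipschitz function of $\log s_d(\Lambda)$ and of the logarithm of the
covolume. We take it equal to $1$ when $s_d\leq Zr_0$ and the covolume satisfies \eqref{detrange}. We take it
equal to $0$ when either condition fails by a factor of $2$. By Cauchy--Schwarz and Proposition \ref{prop5.1},
the square of the remaining part of \eqref{I2} is
\begin{equation}\label{bulk}
\lle\int_{[G]}\Upsilon(\Lambda_g)\Big\|Z^{-3d}\sum_xA(g,x)\Big\|^2d\nu(g).
\end{equation}

Let $u\in Q_0\Lambda_g$ with $|u|\ll Z^2r_0$. Replace $A(g,x)$ by the average of $A(g,x+lu)$ over
$1\leq l\leq Z$, and apply Cauchy--Schwarz to the $\lle Z^{3d}$ values of $x$. This gives
\[
\Big\|Z^{-3d}\sum_xA(g,x)\Big\|^2\lle
Z^{-3d}\sum_{|l|<Z}\frac{Z-|l|}{Z^2}\sum_x\langle A(g,x+lu),A(g,x)\rangle.
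\]
Let $\kappa\geq0$ be a bump function on a small fixed ball about $u_0$. Multiply by
$Z^{-2d}\kappa(u/(Z^2r_0))$ and sum over $u$. On the support of $\Upsilon$, these weights have total mass
$T^{O(\eta)}$. By \eqref{A2}, the term $l=0$ contributes $\lle1/Z$ to \eqref{bulk}.

For $l\neq0$, unfold by \eqref{fold}, and put $u'=lua_1(x)^{-1}\in Q_0\Lambda_y$. By \eqref{cocycle},
\[
\langle A(g,x+lu),A(g,x)\rangle
=\gamma(x)\gamma(x+lu)\,\chi_1(e+u')\big\langle\phi_2(ya_1(e+u')^{-1}),\phi_2(y)\big\rangle.
\]
So this term is $Z^{-2d}$ times an average, over $x$ and $l$, of integrals $\mathcal O$ as in Lemma
\ref{lem6.3}. The weight is
\[
\Xi(\Lambda,u')=\mathbf 1_{u'\in lQ_0\Lambda}\,\Upsilon(\Lambda a_1(x))\,
\kappa\Big(\frac{u'a_1(x)}{lZ^2r_0}\Big)\,\gamma(x+u'a_1(x)),
\]
and it satisfies the hypotheses of that lemma. Altogether,
\[
I(h)\lle Z^{-1/2}+Z^{O(1)}T^{-1/32}.
\]
Taking $Z$ to be a sufficiently small power of $T$ proves the proposition. \qed

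\section{Applications to the Subconvexity Problem}\label{sec7}

\subsection{Proof of Theorem \ref{B}}
By Propositions \ref{prop4.2} and \ref{prop6.1}, the double integral in \eqref{unfold} is $\lle T^{-c_1}$.
Fix $\eta$ so small that this bound is $O(T^{-c_1/2})$. The bound is uniform in the shifts $w_j$ of
\S\ref{notation}, so we may let them tend to zero. Then \eqref{sd} gives
\[
L^S(s,\beta\times\widetilde\sigma)=L^S(s,\pi\times\sigma)=\sum_l\frac{b(l)}{l^s},\qquad
L^S(s,\alpha\times\widetilde\sigma)=\sum_l\frac{\overline{b(l)}}{l^s}.
\]

Let $V$ lie in a bounded subset of $C_c^\infty([1/2,2])$. Write $V(x)=\int\widehat V(y)x^{-iy}dy$, and put
\[
\mathcal S(X)=\sum_l\frac{b(l)}lV\Big(\frac lX\Big).
\]
For $\log X\ll\log T$, we have
\begin{equation}\label{triv}
\mathcal S(X)\ll T^\varepsilon,\qquad\mathcal S(X)\ll T^\varepsilon(X_0/X)^{1/2}+T^{-1}.
\end{equation}
The first bound follows from Cauchy--Schwarz and the Rankin--Selberg bounds. The second follows from a
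contour shift and convexity. By uniform parameter growth, any pole lies at height $\gg T$, so its residue is
negligible.

By Proposition \ref{prop3.3} and the choice of $S$, we can expand $1/m(z)=\sum_r\mathfrak d(r)r^{2iz}$ over
positive rationals $r$, with
\[
\sum_r|\mathfrak d(r)|\max(r,1/r)^c\ll T^\varepsilon.
\]
Let $m^\dagger(z)$ be the part of this series with $T^{-\eta}\leq r\leq T^\eta$. Then $m(z)m^\dagger(z)-1$ is a
finite sum of the same shape, and its coefficients have $\ell^1$-norm $\ll T^{-c\eta+\varepsilon}$.

Let $T^{-\eta}\leq X/X_0\leq T^\eta$. Take
\[
h(s,z)=\widehat{\overline V}(s+z)\,\widehat V(s-z)\,(X/X_0)^{2is}\,m^\dagger(z)
\big(1-T^{4i\eta(z-z_0)}\big),
\]
with $z_0=0$ if there is no pole. This function is admissible.

We now evaluate the double integral in \eqref{unfold}. The first three factors of $h$ alone would give
$\frac12|\mathcal S(X)|^2$. An additional factor $r^{2iz}$ turns this into
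$\frac12\overline{\mathcal S(Xr)}\mathcal S(X/r)$. The factor $m_\infty(s)$ averages $X$ over a range
$X(1+O(T^{-1/2}))$. By the first bound in \eqref{triv}, the double integral is therefore
\[
\tfrac12|\mathcal S(X)|^2-\tfrac12T^{-4i\eta z_0}\,\overline{\mathcal S(XT^{2\eta})}\,\mathcal S(XT^{-2\eta})
+O(T^{-c\eta+\varepsilon}).
\]
The middle term is $O(T^{-\eta/2+\varepsilon})$ by \eqref{triv}. Hence $\mathcal S(X)\ll T^{-\delta_1}$ for some
$\delta_1=\delta_1(n)>0$. After decreasing $\delta_1$, this holds for all $X\geq X_0T^{-\eta}$ with
$\log X\ll\log T$, again by \eqref{triv}.

Write $\prod_{p\in S}L_p(s,\pi\times\sigma)=\sum_lb_S(l)l^{-s}$. Then $\sum_l|b_S(l)|l^{-1+c}\ll1$. The analogue of
$\mathcal S(X)$ for the full $L$-function is
\[
\mathcal S^*(X)=\sum_lb_S(l)l^{-1}\mathcal S(X/l).
\]
It is $O(T^\varepsilon)$ in general. For $X\geq X_0T^{-\eta/2}$ it is $O(T^{-\delta_2})$, where
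$\delta_2=\delta_2(n)>0$. The approximate functional equation \cite[Theorem 5.3]{IK04} and a dyadic partition
now give
\begin{align*}
L(1/2,\pi\times\sigma)&\ll1+T^\varepsilon\sup_{V,\ X\leq X_0T^\varepsilon}X^{1/2}|\mathcal S^*(X)|\\
&\ll X_0^{1/2}T^{\varepsilon}\big(T^{-\eta/4}+T^{-\delta_2}\big).
\end{align*}
Since $X_0^{1/2}\asymp M^{n^2/4}T^{n^2/2}$, Theorem \ref{B} follows. \qed

\subsection{Proof of Theorem \ref{A}}
Let $\pi_f$ be the representation generated by $f$, and $\omega_f$ its central character. At $p\mid M$, its
conductor exponent is $1$. So $\pi_{f,p}$ is either an unramified twist of the Steinberg representation, or is
induced from one unramified and one tamely ramified character.

Let $\sigma$ be the isobaric sum of $n$ copies of $\pi_f|\cdot|^{it}$, and put $\omega=\omega_f|\cdot|^{2it}$.
Then \eqref{sd} holds, and $(\sigma,\omega)$ has Siegel level $M$. Under the hypotheses of Theorem \ref{A}, the
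representation $\sigma$ has uniform parameter growth of size $k+|t|$. Since
$L(1/2,\pi\times\sigma)=L(1/2+it,\pi\times f)^n$, Theorem \ref{A} follows from Theorem \ref{B}. \qed

\end{document}
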